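\documentclass[10pt,leqno]{article}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{indentfirst}
\numberwithin{equation}{section}
\newtheorem{statement}{}[section]
\newtheorem{theorem}[statement]{Theorem}
\newtheorem{proposition}[statement]{Proposition}
\newtheorem{lemma}[statement]{Lemma}
\newtheorem{corollary}[statement]{Corollary}
\newtheorem{definition}[statement]{Definition}
\newcommand\C{\mathbb C}
\newcommand\T{\mathbb T}
\newcommand\D{\mathbb D}
\newcommand\e{{\rm e}}
\newcommand\eps{\varepsilon}
\newcommand\nn{{\mathbf n}}
\newcommand\capa{{\rm Cap}\,}
\newcommand\qed{\hfill $\square$\par\medskip}
\renewcommand\Re{{\rm Re}\,}
\renewcommand\Im{{\rm Im}\,}
\let\phi=\varphi

\title{\bf Approximation numbers of composition operators on the Hardy space: arbitrary symbols, and exact asymptotics at corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
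\maketitle

\noindent{\bf Abstract.} \emph{We estimate from both sides the approximation numbers $a_n$ of an arbitrary composition operator on $H^2$, by an extremal problem for Green potentials weighted by the Nevanlinna counting function. For every compact composition operator, this determines $\log(1/a_n)$ up to $O(\log\log(1/a_n))$, and it determines $a_n$ up to constants when the decay is doubling. We deduce necessary and sufficient conditions for the rates $\e^{-c\sqrt n}$ and $\e^{-cn/\log n}$. For symbols with corners, such as lens maps and conformal maps onto polygons, we prove that $a_n\sim K\e^{-c\sqrt n}$, and we compute $c$ and $K$.}
\medskip

\noindent{\bf Mathematics Subject Classification.} Primary: 47B06 -- Secondary: 30J10; 31A15; 47B33
\medskip

\noindent{\bf Key-words.} approximation numbers; Blaschke product; composition operator; cusp map; Green potential; Hardy space; lens map

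\section{Introduction and notation}

The decay of the approximation numbers $a_n=a_n(C_\phi)$ of a composition operator on $H^2$ is understood for several families of symbols, each with its own method. In \cite{LQR}, Li, Queff\'elec and Rodr\'iguez-Piazza gave an upper bound, in terms of a modulus of continuity, for regular symbols which reach the circle non-tangentially at finitely many points, and a lower bound for real symbols. They obtained the rate $\e^{-c\sqrt n}$ for polygons and the rate $\e^{-cn/\log n}$ for a cusp map, with unspecified constants. Building on Widom's work \cite{Wid}, they later proved that $a_n^{1/n}\to\e^{-1/\capa\phi(\D)}$ (\cite{radius}); this limit is $1$ as soon as $\|\phi\|_\infty=1$. For a class of symmetric outer symbols, Queff\'elec and Seip \cite{QS} found the order of $a_n$ at very smooth contacts and an equivalent of $\log a_n$ at sharp cusps. At a corner, their two bounds differ by a factor $2$ in the exponent. El-Fallah and El Ibbaoui \cite{EE} allow general symbols, provided that the decay is regular and at most polynomial.

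In this paper, we remove all assumptions on the symbol and on the rate. In Section~\ref{general}, we define a function $\gamma$ by a convex extremal problem, and we prove that, for \emph{every} symbol,
\[
\gamma(n)\le a_{n+1}\le C\,\gamma(n)\Big(1+\log\frac{\gamma(n/2)}{\gamma(n)}\Big)^3 .
\]
The last factor cannot be omitted; we do not know its best exponent, which lies between $1/2$ and $3$. In Section~\ref{capacity}, we characterize the symbols having the rates found in \cite{LQR}, and we replace the two general bounds of that paper by a two-sided one. In Section~\ref{corners}, we find an equivalent of $a_n$ itself for symbols with corners. Section~\ref{examples} contains examples. For instance, the lens map of parameter $\theta$ satisfies
\[
a_n\sim\frac1{\sqrt\theta}\exp\Big(-\frac\pi2\,(1-\theta)\sqrt{\frac n\theta}\,\Big).
\]
Our starting point is a formula for $n$-widths due to Fisher and Micchelli (\cite{FM1}, \cite{FM2}; see also \cite{FS}), which we recall with its proof.
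\medskip

\noindent\emph{Notation.} A \emph{symbol} is a non-constant analytic map $\phi\colon\D\to\D$. We write $C_\phi f=f\circ\phi$, and $m_\phi$ is the image under $\phi$ of the normalized Lebesgue measure of $\T$. We set
\[
a_n=\inf\{\|C_\phi-R\|\,;\ {\rm rank}\,R<n\},\qquad \nn(\lambda)=\#\{k\,;\ a_k>\e^{-\lambda}\}.
\]
The set of Blaschke products of degree at most $n$, unimodular constants included, is ${\cal B}_n$. Let $\rho(z,w)=|z-w|/|1-\overline wz|$ and $\Delta(w,r)=\{z\,;\ \rho(z,w)<r\}$. The Green function is $G=-\log\rho$. A measure $\nu$ on $\D$, positive unless otherwise stated, has mass $\|\nu\|$ and potential $G^\nu=\int G(\cdot,w)\,d\nu(w)$. The constants $c,C$, and those implied by $\lesssim$, $\approx$ and $O$, may depend on $\phi$.

\section{Two-sided bound for an arbitrary symbol}\label{general}

Let $w_0=\phi(0)$, and let $N(w)=\sum_{\phi(z)=w}\log(1/|z|)$ be the Nevanlinna counting function, with $N(w_0)=\infty$.

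\begin{definition}
For $w\in\D$ and $t\ge0$, we set
\[
h(w)=\bigg(\frac{1-\e^{-2N(w)}}{1-|w|^2}\bigg)^{1/2},\qquad
\gamma(t)=\inf_{\|\nu\|\le t}\ \sup_{w\in\D}\,h(w)\,\e^{-G^\nu(w)} .
\]
\end{definition}

The weight $h$ vanishes outside $\phi(\D)$. If $\phi$ is univalent and $w=\phi(z)$, then $h(w)^2=(1-|z|^2)/(1-|w|^2)$. Near the circle, $h^2$ is equivalent to the quotient $N(w)/\log(1/|w|)$ of Shapiro's essential norm formula \cite{Sha}. Littlewood's inequality $N\le G(\cdot,w_0)$ shows that $h$ is bounded. Taking convex combinations of measures, one sees that the non-increasing function $\gamma$ is log-convex.

\begin{theorem}\label{main}
For every symbol $\phi$, there is a constant $C$ such that, for $n\ge1$ and $0<\eps\le1$:
\begin{equation}\label{main1}
\gamma(n)\le a_{n+1}\le C\,\eps^{-3}\,\gamma\big((1-\eps)n\big).
\end{equation}
Moreover:
\begin{equation}\label{main2}
a_{n+1}\le C\,\gamma(n)\Big(1+\log\frac{\gamma(n/2)}{\gamma(n)}\Big)^3 .
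\end{equation}
\end{theorem}

We point out three consequences before turning to the proof.
\smallskip

1) If $\gamma(t)\lesssim\gamma(2t)$, or if $a_n\lesssim a_{2n}$, then $a_{n+1}\approx\gamma(n)$. Take $\eps=1/2$.
\smallskip

2) For every compact $C_\phi$,
\[
\log(1/a_{n+1})=\log\big(1/\gamma(n)\big)+O\big(\log\log(1/\gamma(n))\big).
\]
This error term has the right order. Indeed, if $\phi(z)=rz$ with $0<r<1$, then $a_{n+1}=r^n$, whereas $\nu=n\delta_0$ gives $\gamma(n)\lesssim r^n/\sqrt n$. The same example shows that the exponent $3$ in \eqref{main2} cannot be taken below $1/2$.
\smallskip

3) The approximation numbers of a compact composition operator always form a log-convex sequence, up to a factor $O(\log^3(1/a_n))$.
\medskip

The next result is that of Fisher and Micchelli when $\|\phi\|_\infty<1$, and the Borsuk--Ulam argument is theirs. The general case follows by dilation, a device also used in \cite{PT}.

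\begin{proposition}\label{FM}
For every symbol and $n\ge0$, one has $a_{n+1}=\min\limits_{B\in{\cal B}_n}\|{C_\phi}_{\mid BH^2}\|$.
\end{proposition}

\noindent{\bf Proof.} Since $BH^2$ has codimension at most $n$, we have $a_{n+1}\le\|{C_\phi}_{\mid BH^2}\|$.

For the converse, suppose first that $\|\phi\|_\infty<1$. Let $x$ belong to the unit sphere of $\C^{n+1}$. By the Carath\'eodory--Fej\'er theorem, among the functions of $H^\infty$ whose first $n+1$ Taylor coefficients are given by $x$, exactly one has least norm, and it is a positive multiple of some $B_x\in{\cal B}_n$. The least norm depends continuously on $x$. By uniqueness and Montel's theorem, $x\mapsto B_x$ is odd, and continuous for locally uniform convergence. Hence the compact operator $T_xg=(B_xg)\circ\phi$ is norm-continuous in $x$.

A unit vector $g$ at which $T_x$ attains its norm cannot vanish at $0$, since $g/z$ would do better. So the largest eigenvalue of $T_x^*T_x$ is simple, and its unit eigenvector $g_x$ with $g_x(0)>0$ is a continuous even function of $x$. If $R$ has rank at most $n$, then $x\mapsto R(B_xg_x)$ is an odd continuous map from $S^{2n+1}$ to a space of real dimension at most $2n$. It has a zero $x$ by the Borsuk--Ulam theorem, and then $\|C_\phi-R\|\ge\|T_x\|$. Thus $a_{n+1}\ge\inf_B\|{C_\phi}_{\mid BH^2}\|$.

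For any symbol, let $\phi_r(z)=\phi(rz)$. As $a_{n+1}(C_{\phi_r})\le a_{n+1}$, there is $B_r\in{\cal B}_n$ with $\|(B_rg)\circ\phi_r\|\le(a_{n+1}+1-r)\|g\|$ for all $g\in H^2$. Along a sequence $r\to1$, $B_r$ converges locally uniformly to some $B\in{\cal B}_n$, and we get $\|(Bg)\circ\phi\|\le a_{n+1}\|g\|$. \qed

\begin{lemma}\label{pointwise}
For every finite Blaschke product $B$ and $0<\eta<1$:
\[
\sup_\D|B|\,h\ \le\ \|{C_\phi}_{\mid BH^2}\|\ \le\ C\eta^{-1}\sup_\D|B|^{1-\eta}h .
\]
\end{lemma}

\noindent{\bf Proof.} Let $I$ be the Blaschke product formed with the zeros of $\phi-w$, so that $|I(0)|=\e^{-N(w)}$. For $f\in H^2$, we have $f\circ\phi-f(w)\in IH^2$. The distance from $1$ to $IH^2$ is $(1-|I(0)|^2)^{1/2}$, whence $\|f\circ\phi\|^2\ge|f(w)|^2(1-\e^{-2N(w)})$. Taking for $f$ the product of $B$ by the normalized reproducing kernel at $w$, we obtain the first inequality.

For the second one, we use the change of variable formula (\cite{Sha}), with the normalized area measure:
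\[
\|f\circ\phi\|^2=|f(w_0)|^2+2\int_\D|f'|^2N\,dA .
\]
Since $x/(1-\e^{-2x})$ increases, Littlewood's inequality gives $N\le C\,h^2\,G(\cdot,w_0)$. Let $\beta=\sup|B|^{1-\eta}h$ and $f=Bg$, with $\|g\|=1$. Then $|f(w_0)|\le|B(w_0)|h(w_0)\le\beta$, and $|f'|^2N\le C\beta^2|B|^{2\eta-2}|f'|^2G(\cdot,w_0)$. Away from the zeros of $B$, with any local branch of $B^\eta$,
\[
B^{\eta-1}f'=\eta^{-1}(B^\eta g)'+(1-\eta^{-1})B^\eta g' .
\]
The subharmonic function $|B|^{2\eta}|g|^2$ has Laplacian $4|(B^\eta g)'|^2$ there, and it is majorized by the Poisson integral of $|g|^2$. By the Riesz decomposition, $\int|(B^\eta g)'|^2G(\cdot,w_0)\,dA\le C$. The same holds for $g'$, and so $\|f\circ\phi\|\le C\beta/\eta$. \qed

The following lemma takes the place of the usual regularity assumptions.

\begin{lemma}\label{spread}
There is $r_0\in(0,1/2)$, depending only on $\phi$, with the following property. If $v\ge0$ is superharmonic and $v\ge\lambda+\log h$ on $\D$, then, for $0<\eta<1$:
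\[
v(z)\ge(1-\eta)\big(\lambda+\log h(w)-1\big)\qquad\text{whenever }\rho(z,w)\le r_0\eta^2/2 .
\]
\end{lemma}

\noindent{\bf Proof.} For $r<1$, let $N_r(w)=\sum_{\phi(z)=w}\log^+(r/|z|)$. This function vanishes near $\T$ and tends to $\infty$ at $w_0$. Elsewhere it is continuous (Hurwitz's theorem) and subharmonic (Jensen's formula). By the maximum principle, every component of $\{N_r>s\}$, $s>0$, contains $w_0$. As $N_r$ increases to $N$, the set $\{N>s\}$ is open and connected.

Choose $r_0<1/2$ such that $\{N>1\}$ lies in no closed disk $\overline\Delta(w,r_0)$. Let $h(w)>0$ and $s=\min(1,N(w)/2)$. There is an arc $J$ in $\{N>s\}\cap\overline\Delta(w,r_0)$ joining $w$ to $\partial\Delta(w,r_0)$. For $z\in J$, we have $1-\e^{-2N(z)}\ge\frac12(1-\e^{-2N(w)})$ and $1-|z|^2\le3(1-|w|^2)$. Hence $v\ge\lambda+\log h(w)-1$ on $J$.

By Beurling's projection theorem (\cite{GM}, Chapter~III), the harmonic measure of $J$ in $\Delta(w,r_0)\setminus J$, at $z$, is at least $1-\frac4\pi\sqrt{\rho(z,w)/r_0}\ge1-\eta$. The minimum principle ends the proof. \qed

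We now pass from measures to Blaschke products, by means of weighted Fekete points (see \cite{ST} for this classical tool).

\begin{lemma}\label{fekete}
There is an absolute constant $C_0\ge2$ such that, for $0<\eta\le1/C_0$ and $n\ge1$:
\[
\beta:=\inf_{B\in{\cal B}_n}\sup_\D|B|^{1-\eta}h\le C\eta^{-2}\,\gamma\big((1-C_0\eta)n\big).
\]
\end{lemma}

\noindent{\bf Proof.} We need the following form of the minimum modulus theorem: if $s\ge0$ is superharmonic in $\D$, then $s\le C_1s(0)$ on some circle $|z|=r$ with $1/4\le r\le1/2$, where $C_1$ is absolute. For the harmonic part of $s$, this is Harnack's inequality. For the potential part, it follows from $G(z,\zeta)\le G(|z|,|\zeta|)$ and $\int_{1/4}^{1/2}G(r,x)\,dr\lesssim\log(1/x)$. We take $C_0=C_1+2$.

Put $q=1-\eta$, $u=\log h$ and $\delta=r_0\eta^2/2$. Choose $z_0,\ldots,z_n$ such that
\[
\sum_iu(z_i)-q\sum_{i<j}G(z_i,z_j)
\]
is within $1$ of its supremum, which is finite. Let $v_i=q\sum_{j\ne i}G(\cdot,z_j)$ and $t_i=v_i(z_i)$. Moving $z_i$ alone, we see that $u-v_i\le u(z_i)-t_i+1$ on $\D$. This has two consequences. First,
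\begin{equation}\label{fek1}
\log\beta\le u(z_i)-t_i+1 .
\end{equation}
Second, by Lemma~\ref{spread}, $v_i\ge q(t_i-2)$ on $\Delta(z_i,\delta)$. Apply the minimum modulus theorem to $v_i-q(t_i-2)$ in this disk. We get a circle $\Gamma_i=\partial\Delta(z_i,r_i)$, $\delta/4\le r_i\le\delta/2$, on which $v_i\le(1+C_1\eta)t_i+2C_1$. The function $V=q\sum_{j=0}^nG(\cdot,z_j)$ therefore satisfies
\begin{equation}\label{fek2}
V\le(1+C_1\eta)\,t_i+2C_1+\log(4/\delta)\qquad\text{on }\Gamma_i .
\end{equation}

Let now $\|\nu\|\le(1-C_0\eta)n$ and $b=\sup h\,\e^{-G^\nu}$. By Lemma~\ref{spread} and \eqref{fek1},
\[
G^\nu\ge q\big(u(z_i)-\log b-1\big)\ge q\big(t_i+\log(\beta/b)-2\big)\qquad\text{on }\Gamma_i .
\]
Suppose that $\log(\beta/b)\ge2+2C_1+\log(4/\delta)$. Then \eqref{fek2} gives $qV\le(1+C_1\eta)G^\nu$ on every $\Gamma_i$. Outside the disks $\overline\Delta(z_i,r_i)$, the function $V$ is harmonic, and it vanishes on $\T$; so the inequality holds there too. The mean of $G(\cdot,\zeta)$ on $|z|=r$ is $\min(\log\frac1r,\log\frac1{|\zeta|})$. Taking means with $r$ close to $1$, we get
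\[
q^2(n+1)\le(1+C_1\eta)\|\nu\| .
\]
This is impossible, because $q^2/(1+C_1\eta)\ge1-C_0\eta$. Hence $\beta\le Cb/\delta$. \qed

\noindent{\bf Proof of Theorem~\ref{main}.} If $\nu$ counts the zeros of $B$, then $|B|=\e^{-G^\nu}$. So Proposition~\ref{FM} and Lemma~\ref{pointwise} give $\gamma(n)\le a_{n+1}$. Lemmas~\ref{pointwise} and~\ref{fekete}, with $\eta=\eps/C_0$, give the other half of \eqref{main1}. In particular $\gamma>0$, since $C_\phi$ is injective.

By log-convexity, $\gamma((1-\eps)n)\le\gamma(n)\,[\gamma(n/2)/\gamma(n)]^{2\eps}$ for $\eps\le1/2$. The choice $1/(2\eps)=1+\log[\gamma(n/2)/\gamma(n)]$ yields \eqref{main2}. \qed

\section{Capacity and boundary behavior}\label{capacity}

In applications, it is convenient to invert $\gamma$. Let
\[
M(\lambda)=\inf\{\|\nu\|\,;\ G^\nu\ge\lambda+\log h\text{ on }\D\}.
\]
Then, for $0<\eps<1$:
\begin{equation}\label{count}
M(\lambda)\le\nn(\lambda)\le(1-\eps)^{-1}M\big(\lambda+\log(C\eps^{-3})\big)+1 .
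\end{equation}
The first inequality comes from Proposition~\ref{FM} and Lemma~\ref{pointwise} with $n=\nn(\lambda)$, and the second one from \eqref{main1}.

The Green capacity $\capa E$ of an open set $E$ is the supremum of the masses of the measures $\sigma$ with compact support in $E$ such that $G^\sigma\le1$. When it is finite, there is a measure $\nu_E$ of mass at most $\capa E$ whose potential equals $1$ on $E$. The sets $\{h>\e^{-s}\}$ are open, and we put $\Theta(s)=\capa\{h>\e^{-s}\}$.

\begin{corollary}\label{cap}
For every symbol:
\begin{equation}\label{capineq}
\sup_{s<\lambda}\,(\lambda-s)\,\Theta(s)\le M(\lambda)\le\sum_{k\ge0}\Theta(\lambda-k).
\end{equation}
Consequently, with $s\to\infty$:

1) for $0<\beta\le1$, $a_n\lesssim\e^{-bn^\beta}$ for some $b>0$ if and only if $\Theta(s)=O(s^{1/\beta-1})$;

2) $a_n\lesssim\e^{-bn/\log n}$ for some $b>0$ if and only if $\Theta(s)=O(\log s)$;

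3) for $\beta>0$, $a_n\lesssim n^{-\beta}$ if and only if $\Theta(s)=O(\e^{s/\beta})$.
\end{corollary}

\noindent{\bf Proof.} If $\nu$ is admissible for $M(\lambda)$ and $\sigma$ for $\Theta(s)$, then
\[
\|\nu\|\ge\int G^\sigma d\nu=\int G^\nu d\sigma\ge(\lambda-s)\|\sigma\| .
\]
On the other hand, $\sum_{k\ge0}\nu_{\{h>\e^{k-\lambda}\}}$ is admissible for $M(\lambda)$. This proves \eqref{capineq}. The three decay conditions mean that $\nn(\lambda)$ is $O(\lambda^{1/\beta})$, $O(\lambda\log\lambda)$ and $O(\e^{\lambda/\beta})$, respectively. Use \eqref{count} with $\eps=1/2$, and \eqref{capineq} with $\lambda=2s$ or $\lambda=s+1$. Note that $\Theta(s)=0$ for $s$ near $-\infty$. \qed

As $\Theta(s)$ increases to $\capa\phi(\D)$, we also recover the $H^2$ case of the formula of \cite{radius}. Next, let
\[
h_k=\sup\{h(w)\,;\ 2^{-k-1}<1-|w|\le2^{-k}\},\qquad S(\lambda)=\sum_{k\ge0}(\lambda+\log h_k)^+ .
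\]

\begin{corollary}\label{radial}
For every symbol, $\nn(\lambda)\ge c\,S(\lambda-2)$. If $\phi(\D)$ lies in a polygon with vertices on $\T$, then also $\nn(\lambda)\le C\,S(\lambda+C)+1$.
\end{corollary}

\noindent{\bf Proof.} Pick $w_k$ in the $k$-th annulus with $h(w_k)\ge h_k/\e$, and let $\nu$ be admissible for $M(\lambda)$. By Lemma~\ref{spread}, $G^\nu\ge\frac12(\lambda+\log h_k-2)^+$ on $\partial\Delta(w_k,r_0/8)$. The mean of $G(\cdot,\zeta)$ on this circle, for the harmonic measure at $w_k$, is $\min(G(w_k,\zeta),\log(8/r_0))$. Since $G(w_k,\zeta)\le G(|w_k|,|\zeta|)$, the sum of these means over $k$ is bounded uniformly in $\zeta$. Hence $S(\lambda-2)\lesssim\|\nu\|$.

If the polygon has vertices $\xi_j$, each of its points in the $k$-th annulus is at bounded hyperbolic distance from one of the points $(1-2^{-k})\xi_j$. Placing the mass $C(\lambda+\log h_k)^+$ at each of them gives $M(\lambda)\lesssim S(\lambda)$. We conclude by \eqref{count}. \qed

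\noindent{\bf Remark.} The hypotheses of the two general theorems of \cite{LQR} yield one-sided bounds for $h_k$, for large $k$. That of Theorem~3.2 gives directly $h_k^2\gtrsim2^k\omega^{-1}(2^{-k})$. That of Theorem~2.3 gives $h_k^2\lesssim2^k\omega^{-1}(C2^{-k})$, through the inequality $N(w)\lesssim m_\phi\{|z|\ge1-C(1-|w|)\}$, valid for $|w|$ near $1$ (\cite{LLQR}). Corollary~\ref{radial} needs neither continuity nor real values.

\section{Symbols with corners}\label{corners}

For $\xi\in\T$, the map $W_\xi(w)=\log\frac{\xi+w}{\xi-w}$ sends $\D$ onto the strip $\{x+iy\,;\ |y|<\pi/2\}$, and $\xi$ to $+\infty$.

\begin{definition}\label{defcorner}
A symbol $\phi$, continuous on $\overline\D$, \emph{has corners} if $|\phi|<1$ except at $\zeta_1,\ldots,\zeta_p\in\T$ ($p\ge1$), the points $\xi_j=\phi(\zeta_j)\in\T$ are distinct, and, for large $\Re Z$,
\[
W_{\xi_j}\circ\phi\circ W_{\zeta_j}^{-1}(Z)=\theta_jZ+d_j+\eps_j(Z).
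\]
Here $0<\theta_j<1$; the function $\eps_j$ is $C^2$ up to the boundary; $\eps_j,\eps_j',\eps_j''$ are $O(\e^{-\delta\Re Z})$ for some $\delta\in(0,1)$; and $\alpha_j^\pm:=\frac\pi2(1-\theta_j)\mp\Im d_j>0$.
\end{definition}

Thus the image has a corner of opening $\pi\theta_j$ at $\xi_j$, whose sides make the angles $\alpha_j^\pm$ with $\T$. We do not assume that $\phi$ is univalent. Let
\[
s_j^\pm=\frac1{2\pi\alpha_j^\pm},\qquad s_j=s_j^++s_j^-,\qquad \kappa_j=\frac{1-\theta_j}{2\theta_j},\qquad
\ell_j=\frac12\Big(\frac{\Re d_j}{\theta_j}-\log\theta_j\Big),
\]
\[
A_j=\frac{s_j}{2\kappa_j}=\frac{\theta_j}{2\alpha_j^+\alpha_j^-},\qquad A=\sum_jA_j .
\]
Let $F=\overline{\phi(\D)}\cap\D$. Let $U$ be equal to $1$ on $F$, and to the harmonic measure of $F$ on $\D\setminus F$. Since $F$ is connected, $U$ is continuous. It is a bounded superharmonic function which tends to $0$ on $\T\setminus\{\xi_1,\ldots,\xi_p\}$, so $U=G^\sigma$ for a measure $\sigma$ carried by $F$. We shall see that the \emph{renormalized capacity}
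\[
{\cal C}=\lim_{X\to\infty}\Big[\sigma\{\Re W_{\xi_j}\le X\text{ for all }j\}-X\sum_js_j\Big]
\]
exists.

\begin{theorem}\label{corner}
If $\phi$ has corners, then
\[
a_n\sim K\,\e^{-\sqrt{n/A}},\qquad\text{where}\quad\log K=\frac1A\Big(\frac{\cal C}2+\sum_jA_j\ell_j\Big).
\]
\end{theorem}

\noindent{\bf Proof.} It suffices to prove that, as $\lambda\to\infty$:
\begin{equation}\label{weyl}
\nn(\lambda)=A\lambda^2+\Big({\cal C}+2\sum_jA_j\ell_j\Big)\lambda+o(\lambda).
\end{equation}

1) \emph{Preliminaries.} When we work near $\xi_j$, we use the coordinate $W=x+iy=W_{\xi_j}(w)$, and we often drop the index $j$. For $R$ large, the \emph{ends} $E_j=\{x>R\}$ are disjoint. In each of them, $\phi(\T)$ consists of two graphs $\Gamma^\pm$ over the $x$-axis, and $F$ is the region between them. These graphs approach the lines $y=y^\pm:=\pm(\pi/2-\alpha^\pm)$ at the rate $O(\e^{-\delta x})$, together with two derivatives. The normalized Lebesgue measure of $\T$ is $dx/(2\pi\cosh x)$ on each side of the strip. A change of variable therefore gives
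\begin{equation}\label{pull}
dm_\phi=\frac1\pi\,\e^{-x+2\ell-2\kappa x}\big(1+O(\e^{-\delta x})\big)\,dx\qquad\text{on }\Gamma^\pm .
\end{equation}

Above $\Gamma^+$, the bounded harmonic function $U-(\pi/2-y)/\alpha^+$ vanishes for $y=\pi/2$ and is $O(\e^{-\delta x})$ on $\Gamma^+$. Comparison with $\e^{-\delta x}\cos\delta y$ shows that it is $O(\e^{-\delta x})$. So is its gradient, up to $\Gamma^+$, by the boundary estimates for the Dirichlet problem with $C^2$ boundary and data (\cite{GT}, Section~8.11). The same argument applies below $\Gamma^-$. Increasing $R$, we get
\begin{equation}\label{equil}
d\sigma=s^\pm\big(1+O(\e^{-\delta x})\big)\,dx\qquad\text{on }\Gamma^\pm ,
\end{equation}
with positive density. In particular, ${\cal C}$ exists. We define $k=k_j$ by $\e^{2\pi k}=s^+/s^-$, that is,
\begin{equation}\label{k}
s^\pm=\frac{s\,\e^{\pm\pi k}}{2\cosh\pi k}\,\cdot
\end{equation}

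2) \emph{Lower estimate.} We may assume that $\nn(\lambda)$ is finite. By Proposition~\ref{FM}, there is $B\in{\cal B}_{\nn(\lambda)}$ with $\|{C_\phi}_{\mid BH^2}\|\le\e^{-\lambda}$. Let $v=-\log|B|$. Then $\int v\,d\sigma$ is the sum of the values of $U$ at the zeros of $B$, so
\begin{equation}\label{low0}
\nn(\lambda)\ge\int v\,d\sigma .
\end{equation}

By Lemma~\ref{pointwise}, $v\ge\lambda+\log h$. For each $\eta$, the compact set $F_0=F\setminus\bigcup E_j$ is covered by finitely many disks $\Delta(w,r_0\eta^2/2)$ with $h(w)>0$. Hence Lemma~\ref{spread} gives
\begin{equation}\label{low1}
\int_{F_0}v\,d\sigma\ge\lambda\,\sigma(F_0)-o(\lambda).
\end{equation}

In the end $E_j$, put $X=\lambda/\kappa$ and $T_j=\{R<x<X\}$. We test the operator on $Bg$, where
\[
g=\frac{\e^{W/2-ikW}}{1+\e^{W-X}},\qquad\|g\|^2=\frac{2\cosh\pi k}\pi\,\big(X+O(1)\big).
\]
Since $\int|Bg|^2dm_\phi\le\e^{-2\lambda}\|g\|^2$ and $\sigma(T_j)=sX+O(1)$, Jensen's inequality gives
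\[
\int_{T_j}\log\Big(|Bg|^2\frac{dm_\phi}{d\sigma}\Big)d\sigma\le\sigma(T_j)\Big(-2\lambda+\log\frac{2\cosh\pi k}{\pi s}\Big)+O(1).
\]
By \eqref{pull}, \eqref{equil} and \eqref{k}, we have on $\Gamma^\pm\cap T_j$:
\[
\log\Big(|g|^2\frac{dm_\phi}{d\sigma}\Big)=2\ell-2\kappa x\mp2k\alpha^\pm+\log\frac{2\cosh\pi k}{\pi s}+O(\e^{-\delta x}+\e^{x-X}).
\]
As $s^+\alpha^+=s^-\alpha^-$, the terms $\mp2k\alpha^\pm$ contribute only $O(1)$ to the integral. Therefore
\[
\int_{T_j}v\,d\sigma\ge\lambda\,\sigma(T_j)+s\Big(\ell X-\frac{\kappa X^2}2\Big)-O(1)=\lambda\,\sigma(T_j)+2A_j\ell_j\lambda-A_j\lambda^2-O(1).
\]
Finally, $\sigma(F_0)+\sum_j\sigma(T_j)={\cal C}+2A\lambda+o(1)$. With \eqref{low0} and \eqref{low1}, this gives the lower estimate in \eqref{weyl}.
\medskip

3) \emph{Moving the charge inside the corners.} The Green function of the strip is
\[
G(W,W')=\frac12\log\Big(1+\frac{2\cos y\cos y'}{\cosh(x-x')-\cos(y-y')}\Big).
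\]
Let $e_{x'}(W)=\e^{-|x-x'|}\cos y$, and let $y'$ stay in a compact subinterval of $(-\pi/2,\pi/2)$. Then $G\gtrsim e_{x'}(W)$. When $|W-W'|$ is bounded below, $G$ and its first two derivatives in $W'$ are $O(e_{x'}(W))$. Near the diagonal, $G$ has a logarithmic singularity and $|\nabla G|\lesssim1/|W-W'|$.

If $P(y)$ is continuous and piecewise affine, with $P(\pm\pi/2)=0$, let $\mu_P$ be the signed measure $-\frac1{2\pi}P''(dy)\,dx$. Its potential is $P(y)$. Since $G$ is even in $x-x'$, the potential of $a(x)\mu_P$ is $a(x)P(y)$ for every affine function $a$.

Let $P_0=\min\{1,(\pi/2-y)/\alpha^+,(\pi/2+y)/\alpha^-\}$, so that $\mu_{P_0}=s^\pm dx$ on the lines $y=y^\pm$. Fix $y^-<y_1<y_2<y^+$, with $y_1$ and $y_2$ on either side of the point where the last two functions in this minimum are equal. Define continuous functions $P$ and $Q$, affine on $[y_1,y_2]$, by
\[
\begin{array}{lll}
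P=(\pi/2+y)/\alpha^-, & Q=k\,(y+\pi/2) & \text{for }y\le y_1,\\[2pt]
P=(\pi/2-y)/\alpha^+, & Q=k\,(y-\pi/2) & \text{for }y\ge y_2 .
\end{array}
\]
Then $P\ge P_0$, $P(y^\pm)=1$ and $Q(y^\pm)=\mp k\alpha^\pm$. On the line $y=y_i$, we have $\mu_P=p_i\,dx$ and $\mu_Q=q_i\,dx$, with $p_i>0$, $p_1+p_2=s$ and $q_1+q_2=0$.

Fix $0<\eta<1$ and an integer $L>\max(R,1/\eta)$, so large that the half-lines $\{x\ge L,\ y=y_i\}$ are at a positive distance from $\phi(\T)$ in the strip. Let $\chi(x)=[(x-L)^+-(x-2L)^+]/L$, and consider the positive measure
\[
\sigma'=\sigma+\sum_j\chi\cdot(\mu_P-\sigma),
\]
each term of the sum being taken in its own end.

The potential of $(x-L)^+\mu_{P-P_0}$ is $(x-L)^+(P-P_0)(y)+O(e_L)$. This is clear for $x\le L$; for $x\ge L$, write $(x'-L)^+=(x'-L)+(L-x')^+$. The same holds with $2L$. Hence the potential of $\chi\mu_{P-P_0}$ is at least $-C(e_L+e_{2L})/L$.

Next, consider the part of $\chi\cdot(\mu_{P_0}-\sigma)$ lying in $m\le x<m+1$. By \eqref{equil}, the two densities, as well as the two supports, differ by $O(\e^{-\delta m})$. By the bounds for $G$ and $\nabla G$, its potential is $O(\e^{-\delta m/2}e_m)$. Altogether:
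\begin{equation}\label{sigmaprime}
G^{\sigma'}\ge1-\sum_j\sum_{m\ge L}b_m\,e_{j,m}\qquad\text{on }F .
\end{equation}
Here $e_{j,m}$ is the function $e_m$ in the $j$-th coordinate, $b_m=C\e^{-\delta m/2}$ for $m\ne L,2L$, and $\sum b_m\le C/L\le C\eta$, with $C$ independent of $L$.

Write $\sigma'=\sigma_0+\sum_j{\bf 1}_{\{x>2L\}}\mu_P$. The measure $\sigma_0$ has compact support, and
\begin{equation}\label{mass0}
\|\sigma_0\|={\cal C}+2L\sum_js_j+O(\eta).
\end{equation}
Its potential is continuous, because $\sigma_0$ is dominated by $\sigma+\sum_j\mu_P$, whose potential is continuous.

There is a finitely supported measure $\sigma_1$ with $G^{\sigma_1}\ge G^{\sigma_0}$ and $\|\sigma_1\|\le\|\sigma_0\|+\eta$. To see this, replace $G$ by $G_t=\min(G,t)$. For large $t$, this does not change the potential of $\sigma_0$ outside a fixed compact neighborhood of its support. By Dini's theorem, it changes it on that neighborhood by a factor arbitrarily close to $1$. Now $\log G_t(z,\cdot)$ is Lipschitz for the hyperbolic metric, uniformly in $z$. So it suffices to cut the support into small pieces, to concentrate the mass of each piece at one of its points, and to multiply by a factor slightly larger than $1$.
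\medskip

4) \emph{The Blaschke product.} From now on, $\eta$, $L$ and $\sigma_1$ are fixed, and $\lambda\to\infty$. Consider the signed measure
\[
\tau_\lambda=\sum_j{\bf 1}_{\{x>2L\}}\big[(\lambda+\ell-\kappa x)\mu_P+\mu_Q\big]=\tau_0+\lambda(\sigma'-\sigma_0).
\]
The potential $H=G^{\tau_0}$ is locally bounded. In the $j$-th end, it differs from $(\ell-\kappa x)P(y)+Q(y)$ by $o(1)$ as $x\to\infty$. Hence
\begin{equation}\label{H}
H=\ell-\kappa x\mp k\alpha^\pm+o(1)\qquad\text{along }\Gamma^\pm .
\end{equation}
Since $q_1+q_2=0$, the positive part of $\tau_\lambda$ has mass
\begin{equation}\label{mass1}
\|\tau_\lambda^+\|=\sum_j\frac{s_j(\lambda+\ell_j-2\kappa_jL)^2}{2\kappa_j}+O(1)=A\lambda^2+\sum_j(2A_j\ell_j-2Ls_j)\lambda+O(1).
\end{equation}

On the line $y=y_i$, the density of $\tau_\lambda$ is $\kappa p_i(X-x)+O(1)$, where $X=\lambda/\kappa$. Let $D$ be a large constant. Starting from $x=2L$, cut off consecutive intervals $I$ of mass $1$, as long as they lie in $x\le X-D$. Their lengths are at most $C/D$. Replace each of them by a unit mass at its barycenter $x_I$. By Taylor's formula, this changes the potential on $\phi(\T)\cap\D$ by at most $C\sum_I|I|^2\e^{-|x-x_I|}\le C/D$. We fix $D$ so that the total change, over all the lines, is at most $\eta$. What remains of $\tau_\lambda^+$ has bounded mass and lies within bounded distance of the points $W=X$. On $\phi(\T)\cap\D$, its potential is dominated by that of a bounded number of unit masses at these points.

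Let $B$ have the following zeros:
\begin{itemize}
\item the unit masses just described;
\item $\lceil\lambda\sigma_1(\{w\})\rceil$ zeros at each atom $w$ of $\sigma_1$;
\item $\lceil C\lambda b_m\rceil$ zeros at the point $W=m$ of each end, for $L\le m\le\sqrt\lambda$, where $C$ is such that $CG(\cdot,m)\ge e_m$;
\item $\lceil\eta\lambda\rceil$ zeros at $w=0$.
\end{itemize}
By \eqref{mass0} and \eqref{mass1}, for large $\lambda$:
\begin{equation}\label{degree}
\deg B\le A\lambda^2+\Big({\cal C}+2\sum_jA_j\ell_j+C\eta\Big)\lambda ,
\end{equation}
with $C$ independent of $\eta$. Moreover $G^{\tau_\lambda^+}+\lambda G^{\sigma_1}\ge H+\lambda G^{\sigma'}$, and $\lambda\sum_{m>\sqrt\lambda}b_m\to0$. So \eqref{sigmaprime} gives, for large $\lambda$:
\begin{equation}\label{Bsmall}
|B(w)|\le\e^{-\lambda+2\eta}\,|w|^{\eta\lambda}\,\e^{-H(w)}\qquad\text{on }\phi(\T)\cap\D .
\end{equation}

5) \emph{Upper estimate.} Let $\mu=\e^{-2H}m_\phi$. We claim that the embedding $H^2\to L^2(|w|^{2\eta\lambda}\mu)$ has norm at most $1+o(1)$ as $\lambda\to\infty$. By \eqref{pull} and \eqref{H},
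\[
d\mu=\frac{1+o(1)}\pi\,\e^{-x\pm2k\alpha^\pm}dx\qquad\text{along }\Gamma^\pm .
\]
For $g\in H^2$, the function $f=g/(2\cosh(W/2))$ is in the Hardy space of the strip. If $I(y)=\int|f(x+iy)|^2dx$, then $\pi\|g\|^2=I(\pi/2)+I(-\pi/2)$. Also $|g|^2\e^{-x}=(1+o(1))|f|^2$ as $x\to\infty$.

By the Paley--Wiener representation, $\e^{-2ky}I(y)$ is a mixture of exponentials, hence convex. The measures $s^+\delta_{y^+}+s^-\delta_{y^-}$ and $s^+\delta_{\pi/2}+s^-\delta_{-\pi/2}$ have the same mass and the same barycenter. So the integral of this convex function is smaller for the first one. In view of \eqref{k}, this reads
\[
\e^{2k\alpha^+}I(y^+)+\e^{-2k\alpha^-}I(y^-)\le\pi\|g\|^2 .
\]
By Cauchy's estimates, replacing the lines $y=y^\pm$ by the graphs $\Gamma^\pm$, over $x>R'$, changes the $L^2(dx)$ norm of $f$ by $O(\e^{-\delta R'})\|g\|$.

Let $J_j$ be the embedding of $H^2$ into $L^2$ of the restriction of $\mu$ to the part $x>R'$ of $E_j$. We have shown that $\|J_j\|\le1+o(1)$ as $R'\to\infty$. For $i\ne j$, the operator $J_iJ_j^*$ has the bounded kernel $1/(1-z\overline w)$, and the masses of the two measures tend to $0$; so $\|J_iJ_j^*\|\to0$. Hence
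\[
\Big\|\sum_jJ_j^*J_j\Big\|=\big\|(J_iJ_j^*)_{i,j}\big\|\le1+o(1).
\]
For fixed $R'$, the rest of $\mu$ is a finite measure with compact support in $\D$, on which $|w|^{2\eta\lambda}\to0$ uniformly. This proves the claim.

With \eqref{Bsmall}, we get $\|{C_\phi}_{\mid BH^2}\|\le\e^{-\lambda+3\eta}$ for large $\lambda$, so that $\nn(\lambda-3\eta)\le\deg B$. Since $\eta$ is arbitrary, \eqref{degree} gives the upper estimate in \eqref{weyl}. This ends the proof of Theorem~\ref{corner}. \qed

\section{Examples}\label{examples}

\subsection{Lens maps}

In the coordinate $W_1$, the lens map of parameter $\theta\in(0,1)$ is $Z\mapsto\theta Z$. It has two corners, with $d_j=0$ and $\alpha_j^\pm=\pi(1-\theta)/2$. Here $\sigma=\mu_{P_0}$, so that ${\cal C}=0$. Theorem~\ref{corner} gives:
\[
a_n\sim\frac1{\sqrt\theta}\exp\Big(-\frac\pi2\,(1-\theta)\sqrt{\frac n\theta}\,\Big).
\]

The map $\phi(z)=1/(1+(1-z)^\theta)$ has one corner, with the same angles. For it, Queff\'elec and Seip (\cite{QS}, Theorem~1.2) proved that
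\[
\e^{-2\pi(1-\theta)\sqrt{n/2\theta}}\lesssim a_n\lesssim\e^{-\pi(1-\theta)\sqrt{n/2\theta}} .
\]
We obtain $a_n\sim K\,\e^{-\pi(1-\theta)\sqrt{n/2\theta}}$. Their upper bound therefore has the exact order.

\subsection{Polygons}

Let ${\bf P}$ be a convex polygon inscribed in $\T$, whose successive sides cut off arcs of lengths $2\alpha_1,\ldots,2\alpha_p$. Put $\alpha_0=\alpha_p$. The following is the optimal form of \cite{LQR}, Theorem~2.4.

\begin{theorem}
Let
\[
A=\sum_{j=1}^p\frac{\pi-\alpha_{j-1}-\alpha_j}{2\pi\,\alpha_{j-1}\,\alpha_j}\,\cdot
\]
Every symbol with values in ${\bf P}$ satisfies $a_n\lesssim\e^{-\sqrt{n/A}}$. For a conformal map onto ${\bf P}$, one has $a_n\sim K\e^{-\sqrt{n/A}}$, where $K$ is given by Theorem~\ref{corner}, with ${\cal C}=\sum_j(\log\sin\alpha_j)/(\pi\alpha_j)$.
\end{theorem}

\noindent{\bf Proof.} Let $\psi$ map $\D$ conformally onto ${\bf P}$. The Schwarz--Christoffel formula gives $\xi_j-\psi(z)=(1-\overline{\zeta_j}z)^{\theta_j}g_j(z)$, with $g_j$ analytic and non-zero at $\zeta_j$. So $\psi$ has corners. The angles $\alpha_j^\pm$ are $\alpha_{j-1}$ and $\alpha_j$, and $\pi\theta_j=\pi-\alpha_{j-1}-\alpha_j$.

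On the circular segment cut off by the $j$-th side $[\xi,\xi']$, the function $U$ is an affine function of $\arg\frac{w-\xi}{w-\xi'}$. Hence $\sigma=\frac1{2\pi\alpha_j}\,d\log\big|\frac{w-\xi}{w-\xi'}\big|$ on this side. The side has length $2\sin\alpha_j$, and we truncate it at a distance equivalent to $2\e^{-X}$ from its endpoints. The remaining mass is $(X+\log\sin\alpha_j)/(\pi\alpha_j)+o(1)$, which gives ${\cal C}$.

Finally, a symbol with values in ${\bf P}$ has the form $\psi\circ u$, and $a_n(C_{\psi\circ u})\le\|C_u\|\,a_n(C_\psi)$. \qed

For the regular polygon with $p$ sides, the exponent is $\frac\pi p\sqrt{2n/(p-2)}$.

\subsection{The cusp map}

Let $\phi_0$ be the conformal map of $\D$ onto $\{z\in\D\,;\ \Re z>0\}$ which is real on $(-1,1)$ and satisfies $\phi_0(1)=0$. The cusp map of \cite{LQR} is defined by $1/(1-\phi)=1-\frac2\pi\log\phi_0$. Theorem~4.3 of that paper states that $\log(1/a_n)\approx n/\log n$. We find the constant and the next term. The constant $\pi^2/2$ is the one obtained by Queff\'elec and Seip for their family of cusps (\cite{QS}, Theorem~1.1).

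\begin{theorem}
For the cusp map:
\[
\log\frac1{a_n}=\frac{\pi^2}2\,\frac n{\log n-\log\log n+O(1)}\,\cdot
\]
\end{theorem}

\noindent{\bf Proof.} In the coordinate $W=W_1(w)$, the image of $\phi$ is $\{\Re\e^W>1,\ |\Im\e^W|<2\}$. On this set, $x>0$, $|y|\le\arctan2$ and $|y|\lesssim\e^{-x}$. Since $|\phi_0(z)|\approx|1-z|$, we have $\log|1-z|=-\frac\pi4\e^x+O(1)$ for $w=\phi(z)$. As $1-|w|\approx\e^{-x}$, it follows that $\log h\le C-c\,\e^x$ on $\phi(\D)$, and that $\log h\ge-C\e^x$ for $y=0$, $x\ge1$.

The measure $\mu=\frac2{\pi^2}dx$ on the real axis has potential $1-2|y|/\pi\le1$. If $\nu$ is admissible for $M(\lambda)$, then
\[
\|\nu\|\ge\int G^\nu d\mu\ge\frac2{\pi^2}\int_1^{\log\lambda}(\lambda-C\e^x)\,dx\ge\frac2{\pi^2}\,\lambda\log\lambda-C\lambda .
\]

Conversely, $\lambda+\log h\le0$ for $x\ge X=\log\lambda+C$. On $\phi(\D)\cap\{x\le X\}$, the restriction of $\mu$ to $[0,X]$ has potential at least $1-C\e^{-x}-C\e^{x-X}$. Adding bounded masses at $W=0$ and $W=X$ raises this potential to at least $1$. Multiplying by $\lambda+C$, we get an admissible measure.

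Thus $M(\lambda)=\frac2{\pi^2}\lambda\log\lambda+O(\lambda)$. By \eqref{count} with $\eps=1/\lambda$, the same formula holds for $\nn(\lambda)$, and it remains to invert it. \qed

\end{document}
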